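\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ts}{T_{\rm sur}}
\newcommand{\ls}{\lesssim}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{The coupled KPZ equation beyond the trilinear condition:\\ global solutions and blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}
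\maketitle

\begin{abstract}
\noindent
We study the $d$-component coupled Kardar-Parisi-Zhang (KPZ) equation on the circle. Funaki--Hoshino and Hairer--Mattingly obtained global solutions under the trilinear condition, which ties the nonlinearity to the covariance of the noise and makes white noise invariant. We remove this tie. If the nonlinearity is symmetrizable, then for every noise covariance the solution is global, simultaneously for all initial values, and has moments of all orders. For weak noise the bounds are uniform in time and an invariant measure exists. For $d=2$, every hyperbolic nonlinearity gives global solutions. Some assumption is necessary: if the nonlinearity has the complex KPZ equation as a quotient, then every initial value blows up with positive probability. The global bounds come from a pathwise energy estimate and use no invariant measure.
\end{abstract}

\section{Introduction and main results}

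\subsection{Coupled KPZ equation}

The subject of this paper is the equation
\begin{equation}\label{kpz}
\p_th=\tfrac12\p^2h+\tfrac12\Ga(\p h,\p h)+\si\xi,\qquad x\in\T=\R/\mathbb Z,
\end{equation}
for an $\R^d$-valued function $h$, where $\p=\p_x$. Here $\Ga:\R^d\times\R^d\to\R^d$ is a symmetric bilinear map, $\si$ is an invertible matrix and $\xi$ is an $\R^d$-valued space-time white noise. We write $\Ga(a)$ for the matrix $\Ga(a,\cdot)$. The tilt $u=\p h$ solves a system of stochastic Burgers equations with flux $-\frac12\Ga(u,u)$.

Fix a smooth, even, compactly supported mollifier in $x$, and let $\xi^\e$ be the noise smeared at scale $\e$. Funaki and Hoshino \cite{FH} found constant vectors $C^\e$ such that the solutions of
\begin{equation}\label{kpze}
\p_th^\e=\tfrac12\p^2h^\e+\tfrac12\Ga(\p h^\e,\p h^\e)-C^\e+\si\xi^\e
\end{equation}
converge up to a maximal random time $\Ts>0$, for every initial value in the H\"older space $\cC^\theta$, $0<\theta<\frac12$. The limit is what we call the solution of \eqref{kpz}. Our question is whether $\Ts=\infty$.

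\subsection{Trilinear condition and earlier results}

We call $\Ga$ \emph{symmetrizable} if there is a positive definite symmetric matrix $S$ such that
\begin{equation}\label{sym}
(a,b,c)\mapsto S\Ga(a,b)\cdot c\quad\text{is symmetric in }a,b,c .
\end{equation}
Equivalently, $Su\cdot u$ is an entropy of the underlying conservation law. The \emph{trilinear condition} of \cite{FH} is \eqref{sym} for the particular matrix $S=(\si\si^T)^{-1}$. Under that condition, \cite[Theorem 1.3]{FH} shows that a spatial white noise is invariant for $u$, and that $\Ts=\infty$ for almost every initial value. Hairer and Mattingly \cite[Proposition 5.4]{HM} extended this to each fixed initial value by the strong Feller property. The martingale approach of \cite{GP20} also rests on this invariant measure.

The other known case is the Cole-Hopf class, in which
\begin{equation}\label{CH}
(s\Ga(a,b))^i=(sa)^i(sb)^i,\qquad 1\le i\le d,
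\end{equation}
for an invertible matrix $s$. If $s$ is real, the system splits into scalar equations, which are global by \cite{GP17}. To our knowledge these two cases describe the present state of the problem; see also the account in \cite{FFSV}. The a priori estimates of \cite{GP17,ZZZ,Ji} use tools special to scalar equations, such as the comparison principle or a Zvonkin change of the space variable.

The work closest to ours in spirit is that of Hairer and Rosati \cite{HR}. They obtained global solutions of the two-dimensional Navier-Stokes equations with white noise, without an invariant measure, from an energy estimate with a solution-dependent splitting of frequencies. Their Gaussian part has regularity $0-$, while ours has regularity $-\frac12-$.

\subsection{Main results}

Our first theorem assumes no relation between $\Ga$ and $\si$.

\begin{theo}\label{thm1}
Let $\Ga$ be symmetrizable, let $\si$ be arbitrary and let $0<\theta<\frac12$. Then, almost surely, $\Ts=\infty$ for all $h(0)\in\cC^\theta$. For every $T>0$ there are a constant $C$ and a random variable $\Xi_T$ with finite moments of all orders such that, almost surely,
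\begin{equation}\label{main}
\sup_{t\le T}\|h(t)\|_{\cC^\theta}\le\big(\Xi_T+\|h(0)\|_{\cC^\theta}\big)^C\qquad\text{for all }h(0)\in\cC^\theta .
\end{equation}
The same holds for $h^\e$, with moments bounded uniformly in $\e$.
\end{theo}

This contains both cases above: for a real $s$ in \eqref{CH}, take $S=s^Ts$. Even under the trilinear condition it gives more than \cite{FH,HM}, since the null set does not depend on $h(0)$.

\begin{theo}\label{thm2}
Let $\Ga$ be symmetrizable. There is $\si_*=\si_*(\Ga)>0$ such that, if $|\si|\le\si_*$, then $\sup_{t\ge0}\mathbb E\|\p h(t)\|_{\cC^{\theta-1}}^p<\infty$ for all $h(0)\in\cC^\theta$ and $p\ge1$. Moreover, the Markov process $\p h$ has an invariant probability measure.
\end{theo}

For two components, hyperbolicity is enough.

\begin{theo}\label{thm3}
Let $d=2$ and assume that $\Ga(a)$ has real eigenvalues for every $a\in\R^2$. Then, for every $\si$, almost surely $\Ts=\infty$ for all $h(0)\in\cC^\theta$.
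\end{theo}

For fixed $\si$, this covers a set with non-empty interior in the six-dimensional space of all $\Ga$. The trilinear tensors form a four-dimensional subspace.

The last theorem shows that global existence fails for general $\Ga$.

\begin{theo}\label{thm4}
Assume that there is a linear map $\omega:\R^d\to\mathbb C$, not real-valued, with $\omega(\Ga(a,b))=\omega(a)\omega(b)$ for all $a,b$. Then $\mathbb P(\Ts\le t)>0$ for every $h(0)\in\cC^\theta$ and every $t>0$.
\end{theo}

\begin{rem}\rm
Theorems \ref{thm1} and \ref{thm4} settle the Cole-Hopf class: under \eqref{CH}, solutions are almost surely global if and only if $s$ is real. The discussion following Theorem 1.3 of \cite{FH} (arXiv version) asserts global existence for complex $s$ as well, and has to be restricted accordingly.
\end{rem}

\begin{rem}\rm
The model of Erta\c s and Kardar \cite{EK} has
$$\Ga(a,a)=\big(\lambda_1(a^1)^2+\lambda_2(a^2)^2,\ 2\lambda_3a^1a^2\big),\qquad\si={\rm diag}(\si_1,\si_2).$$
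It is trilinear only if $\lambda_2\si_2^2=\lambda_3\si_1^2$. By Theorem \ref{thm3} it is global whenever $\lambda_2\lambda_3\ge0$. By Theorem \ref{thm4} it blows up with positive probability if $\lambda_2\lambda_3<0$ and $\lambda_1=\lambda_3$.
\end{rem}

\begin{rem}\rm
We do not obtain a necessary and sufficient condition on a general $\Ga$. We also do not know whether the smallness of $\si$ in Theorem \ref{thm2} can be dropped.
\end{rem}

\subsection{Notations and organization of the paper}

In Sections \ref{s2}--\ref{s5} we assume \eqref{sym}. Replacing $h$ by $S^{1/2}h$, we take $S=I$. For vectors we abbreviate $fg:=\Ga(f,g)$; this product is commutative but not associative. We put $\cL=\p_t-\frac12\p^2$. The $L^p(\T)$-norm is $\|\cdot\|_p$, and $\|\cdot\|=\|\cdot\|_2$.

The indices $j,k$ run over $1,2,4,\dots$. Let $g_{\le k}$ be given by the Fourier multiplier $\chi(\cdot/k)$, where $\chi$ is smooth and even with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and let $g_{\le k}=0$ for $k<1$. Put
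\begin{gather*}
g_k=\Delta_kg=g_{\le k}-g_{\le k/2},\qquad g_{>k}=g-g_{\le k},\qquad \tilde g_k=\textstyle\sum_{k/8\le j\le8k}g_j,\\
f\prec g=\textstyle\sum_kf_{\le k/16}\,g_k,\qquad f\odot g=\sum_kf_k\tilde g_k .
\end{gather*}
Then $fg=f\prec g+g\prec f+f\odot g$. We use Bernstein's inequalities and the commutator bound
\begin{equation}\label{comm}
\|\Delta_k(f\prec g)-f_{\le k/16}\,g_k\|_p\ls k^{-1}\|\p f_{\le Ck}\|_p\max_{j\sim k}\|g_j\|_\infty ;
\end{equation}
see \cite[Chapter 2]{BCD}. For real $N\ge1$ let
$$\|g\|_{(N)}^2=\av{g,(1-N^{-2}\p^2)^{-1}g}_{L^2}.$$
Then $\|g\|_{(N)}\le\|g\|$, $\|g_{\le k}\|\ls\|g\|_{(N)}$ for $k\ls N$, and $\|g\|_{(N)}\ls\sum_k(1\wedge\frac Nk)\|g_k\|$.

We fix a sufficiently small $\kappa>0$. An exponent $\gamma\pm$ means $\gamma\pm C\kappa$ with an absolute constant $C$, and $c$ denotes small positive constants. Implicit constants may depend on $\Ga$, $\kappa$, the mollifier and an upper bound $\si_0$ for $|\si|$. They do not depend on $\e$ or on the parameters $\de,q$ introduced below.

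Section \ref{s2} recalls the local theory and collects the bounds on the noise. Section \ref{s3} constructs a corrector, and Section \ref{s4} proves the energy estimate. Theorems \ref{thm1}--\ref{thm3} are proved in Section \ref{s5}, and Theorem \ref{thm4} in Section \ref{s6}.

\section{Expansion of the solution and drivers}\label{s2}

\subsection{Preliminary consideration}

This subsection is only a guide. Suppose that $u$ is close to a large constant $b$. The fluctuations then solve $\cL Z=\Ga(b)\p Z+\si\p\xi$. Unless $\Ga(b)$ commutes with $\si\si^T$, the drift changes the covariance of about $|b|$ Fourier modes, and this creates a mean flux of order $|b|$. In the energy balance of the large part $v$ of $u$, that flux costs $\|\p v\|\|v\|$. This is just compatible with Gronwall's inequality, so no power of $\|v\|$ can be lost.

We therefore subtract from $u$ an average of the Gaussian fields $Z$, with $b$ frozen at nearby values of the solution. Such families of constant-coefficient solutions are familiar from quasilinear SPDEs \cite{OW}. We measure the remainder by an energy in which a maximization selects a frequency $N$. This frequency plays the role of the splitting in \cite{HR} and of the dissipation wavenumber in \cite{CS}.

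\subsection{Drivers and local result}

We work with \eqref{kpze} and usually omit $\e$. All fields are then smooth in $x$ for $t>0$. Let $X,Y,W,K$ be the stationary solutions with zero spatial mean of
$$\cL X=\si\p\xi^\e,\qquad\cL Y=\tfrac12\p(XX),\qquad\cL W=\p(XY),\qquad\cL K=\p X .$$
They are derivatives of drivers in \cite{FH}. Put $U=Y+W$ and $w=u-X-U$. Then
\begin{equation}\label{weq}
\cL w=\p G,\qquad G=wX+wU+\tfrac12ww+G_0,
\end{equation}
where $G_0$ is $WX+\frac12UU$ minus its expectation.

For a bounded time interval $J$, let $\Xi_0(J)$ be $2$ plus the norm over $J+[0,1]$ of the driver of \cite[Section 2.2]{FH}, with regularity parameter $\frac12-\kappa$. We restart the spatial means at the left end of $J$, so that the law of $\Xi_0(J)$ depends only on $|J|$. The following is contained in Theorems 2.1 and 3.2 of \cite{FH}, applied with $f(0)=0$ and $2\mu+1=\theta$.

\begin{prop}[\cite{FH}]\label{local}
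Let $0<\theta<\theta'<\frac12$.

{\rm(1)} The drivers converge in every $L^p(\mathbb P)$ as $\e\downarrow0$, and the moments of $\Xi_0(J)$ are bounded uniformly in $\e$. On compact subintervals of $[0,\Ts)$, the solution is a continuous function of the initial value and the driver. If $\Ts<\infty$, then $\|h\|_{\cC^\theta}$ is unbounded on $[0,\Ts)$.

{\rm(2)} Let the solution be alive at $t_0\in J$, and put $R=\Xi_0(J)+\|\p h(t_0)\|_{\cC^{\theta-1}}$. Then it exists on $[t_0,t_0+R^{-C}]$. On this interval $\bar h=h-\int_\T h(t_0)$ satisfies
$$\|\bar h(t)\|_{\cC^\theta}+(t-t_0)\big(\|\bar h(t)\|_{\cC^{\theta'}}+\|w(t)\|_\infty\big)\le R^C .$$
\end{prop}

\subsection{Stochastic estimates}

For $b\in\R^d$, let $\Phi_k(t,x;b)$, $k\ge2$, and $\Phi^\circ_k(t,x;b)$ be the stationary solutions of
$$\cL\Phi_k=\Ga(b)\p\Phi_k+\si\Delta_k\xi^\e,\qquad(\cL+k^2)\Phi_k^\circ=\Ga(b)\p\Phi_k^\circ+\si\xi^\e_{\le k},$$
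where $\Phi_k$ has zero spatial mean. Note that
\begin{equation}\label{taylor}
\p\Phi_k(b)=X_k+\Ga(b)K_k+O(|b|^2)\qquad(b\to0).
\end{equation}
Let $\Pi_k=K_k\otimes\tilde X_k$, and write $y\cdot\Pi_k$ for the contraction $(yK_k)\tilde X_k$. Let $H$ be the primitive of $Y$ with zero mean. For a field $\Psi$, let $|\Psi|_k$ be the supremum of $(|I|^{-1}\int_I|\Psi(t,x;b)|^4dx)^{1/4}$ over $t\in J$, $|b|\le k^2$ and intervals $I$ of length $k^{-3/4}$.

\begin{lemm}\label{noise}
There is a random variable $\Xi=\Xi(J)\ge\Xi_0(J)$, whose moments are bounded uniformly in $\e$ and in the position of $J$, such that the following holds on $J+[0,1]$ for every $q\ge\Xi$. For all $j,k$ and $|t-t'|\le1$,
\begin{gather}
k^{-\frac12}\|X_k\|_\infty+\|Y_k\|_\infty+k^{\frac12}(\|W_k\|_\infty+\|K_k\|_\infty)+\|(G_0-W\prec X)_k\|_\infty\ls(qk)^{0+},\label{N1}\\
\|W(t)-W(t')\|_\infty\ls q^{0+}|t-t'|^{\frac14-},\qquad\|H(t)-H(t')\|_\infty\ls q^{0+}|t-t'|^{\frac12-},\label{N2}\\
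\|\Delta_j\Pi_k\|_\infty\ls(qk)^{0+}(j/k)^{1/2}.\label{N3}
\end{gather}
For $k\ge q$, $\Phi\in\{\Phi_k,\Phi_k^\circ\}$, $l\in\{0,1\}$ and $i\in\{0,1,2\}$,
\begin{equation}\label{N4}
|\p^l\p_b^i\Phi|_k\ls|\si|k^{l-i-\frac12},\qquad\sup_{|b|\le k^2}\|\p^l\p_b^i\Phi\|_\infty\ls k^{l-i-\frac12+}.
\end{equation}
\end{lemm}

\begin{proof}
The driver norm controls $X\in\cC^{-1/2-}$, $Y\in\cC^{0-}$ and $W,K\in\cC^{1/2-}$. It also controls the centered products $Y\otimes Y$ and $W\odot X$ in $\cC^{0-}$, and $W$ in $C^{1/4}_t\cC^{0-}$. Bony's estimates and interpolation then give \eqref{N1} and the first half of \eqref{N2}, once $q^\kappa\ge\Xi_0$.

Let $\beta_p$, $p\ne0$, be the $p$-th Fourier coefficient of $\frac12XX$. By Wick's formula,
$$|\mathbb E\,\beta_p(s)\otimes\overline{\beta_p(s')}|\ls\textstyle\sum_{p'\ne0}e^{-cp'^2|s-s'|}\ls|s-s'|^{-1/2}.$$
Since $\hat H(t,p)=\int_{-\infty}^te^{-2\pi^2p^2(t-s)}\beta_p(s)ds$, we get $\mathbb E|\hat H(t,p)-\hat H(t',p)|^2\ls|t-t'|^{3/2}\wedge|p|^{-3}$. Summing over $p$ gives $\mathbb E|H(t,x)-H(t',x)|^2\ls|t-t'|$.

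Next, $\mathbb E\,\Pi_k=0$, because the covariance of $\hat K(p)$ and $\hat X(p)$ is odd in $p$. The variances of these two coefficients are $O(p^{-2})$ and $O(1)$. Hence $\mathbb E|\Delta_j\Pi_k(t,x)|^2\ls jk\cdot k^{-2}$. Hypercontractivity and Kolmogorov's criterion now give \eqref{N3} and the rest of \eqref{N2}.

For \eqref{N4} we may assume $|\si|=1$. The matrix $\Ga(b)$ is symmetric, so $e^{2\pi\sqrt{-1}\,pr\Ga(b)}$ is unitary. By Duhamel's formula its $i$-th derivative in $b$ is $O(|pr|^i)$, uniformly in $b$. Thus $\Psi=\p^l\p_b^i\Phi(t,\cdot\,;b)$ is a stationary Gaussian field with spectrum in $[-2k,2k]$. Its Fourier coefficients have variance
$$\ls k^{2l}\int_0^\infty e^{-ck^2r}(kr)^{2i}dr\ls k^{2(l-i-1)}.$$
Therefore $(|I|^{-1}\int_I|\Psi|^4)^{1/4}$ has mean $O(k^{l-i-1/2})$. As a function of the underlying white noise it is Lipschitz. By Bernstein's inequality the Lipschitz constant is $\ls|I|^{-1/4}k^{1/4}k^{l-i-1}=k^{l-i-1/2-1/16}$.

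By Gaussian concentration, the first bound in \eqref{N4} fails at a given $(t,b,I)$ with probability at most $e^{-ck^{1/8}}$. The second fails at a given $(t,x,b)$ with probability at most $e^{-ck^{\kappa}}$. The H\"older constants of these fields in $(t,x,b)$ have moments that grow polynomially in $k$. A union bound over a net of polynomial size shows that \eqref{N4} fails at level $k$ with probability $O(k^{-p})$ for every $p$. We take $\Xi$ larger than the last level at which it fails.
\end{proof}

From now on all arguments are pathwise, until Section \ref{s5}. Define
$$M_kg(t)=k^2\int_t^{t+k^{-2}}g_{\le k/16}(s)\,ds .$$
By \eqref{N1} and \eqref{N2}, for $k\ge\sqrt q$,
\begin{equation}\label{moll}
\begin{aligned}
\|W-M_kW\|_\infty+k^{-1}\|\p M_kW\|_\infty+k^{-2}\|\cL M_kW\|_\infty&\ls k^{-\frac12+},\\
\|H-M_kH\|_\infty+k^{-2}\|\cL M_kH\|_\infty&\ls k^{-1+}.
\end{aligned}
\end{equation}

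\section{Construction of the corrector}\label{s3}

\subsection{Definition}

Let $\de\in(0,1)$ be small. Let $q\ge\Xi$ be a large power of $2^{40}$ with $q^\kappa\ge\de^{-1}$. We set
\begin{equation}\label{param}
\begin{gathered}
E=\de^6q^3,\qquad\ell_k=\de q^{1/4}k^{-3/4},\\
n=q^{19/20},\qquad N_0=\de^{-3/4}q^{9/8},\qquad P=q^{5/4},\qquad Q=q^2 .
\end{gathered}
\end{equation}
The number $E$ will be the energy level. Let $J=[t_0,t_1]$, $t_0>0$, be an interval on which the solution exists. We write $[g]=(\int_J\|g\|^2dt)^{1/2}$, and likewise for scalar functions of time. Put
$$a=w_{\le n}\ \text{ on }J,\qquad a(s)=a(t_0)\ \text{ for }s<t_0,$$
and
$$\nu=\|\p_ta\|^{2/3}\wedge E,\qquad\Theta(x)=x^{4/3}\wedge E^{1/2}x,\qquad\cI=q^{-1}\int_J\Theta(\|\p_ta\|)\,dt .$$
For $k\ge q$ let $\mu_k=k^2+\nu$, and let
$$\pi_k^t(ds)=\mu_k(s)e^{-\int_s^t\mu_k}\,ds,$$
a probability measure on $(-\infty,t]$. Fix a Schwartz function $\rho\ge0$ with integral one and spectrum in $[-1,1]$, and put $\rho_k=\ell_k^{-1}\rho(\cdot/\ell_k)$. For a field $\Psi(t,x;b)$ and $l=0,1,2$, define
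$$\av\Psi_k^{(l)}(t,x)=\int\pi_k^t(ds)\int_\R(\p^l\rho_k)(x-y)\,\Psi(t,x;a(s,y))\,dy .$$
We write $\av\Psi_k=\av\Psi_k^{(0)}$, and $\av\Psi_k^*$ for the same average with $\pi_k^t$ replaced by the point mass at $t$.

In the lowest block, $\Phi_q$ will always mean $\Phi_q^\circ$. The corrector and its error are
$$\phi=\sum_{k\ge q}\av{\Phi_k}_k,\qquad\zeta=\p\phi-X,\qquad\cE=\cL\phi-a\,\p\phi-\si\xi^\e .$$
For fixed $\e$ the series converges in $C^\infty$. The values at time $t$ depend on $a$ only through its past. We have $\zeta=\sum_{k\ge q}\zeta^k$, where
\begin{equation}\label{zetak}
\zeta^q=\p\av{\Phi_q}_q-X_{\le q},\qquad\zeta^k=\av{\p\Phi_k-X_k}_k+\av{\Phi_k-\Phi_k(0)}_k^{(1)}\quad(k>q).
\end{equation}
Since $k^{-3/4}\le\ell_k$, the spectrum of $\zeta^k$ lies in $\{|p|\le4k\}$, and also in $\{|p|\ge k/4\}$ if $k>q$.

The cost of freezing the coefficient is measured by
$$d_k^2=\ell_k^2\|\p a(t)\|^2+\int\pi_k^t(ds)\|a(t)-a(s)\|^2,\qquad A=\sum_{k\ge q}k^{1/2}d_k .$$
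Finally, put $m=P+\|a\|_\infty+A$.

\subsection{Estimates}

\begin{lemm}\label{corr}
Assume $\|a\|_\infty\le q^2$ on $J$. Then
\begin{equation}\label{zsup}
\|\zeta^k\|_\infty\ls k^{0+}\big(k^{1/2}\wedge q^2k^{-1/2}\big),\qquad k\ge q .
\end{equation}
If also $\|a\|^2\ls E$ on $J$, then the following bounds hold.
\begin{gather}
[A]^2+q^{-1}[\nu]^2\ls\de^2[\p a]^2+\cI,\label{Abd}\\
\|\cE\|\ls|\si|\big(q^{3/2}+A+\de\|\p a\|+q^{-1/2}\nu\big),\label{Ebd}\\
\|\zeta^k\|\ls k^{1/2}\wedge q^{3/2}k^{-1/2},\qquad\|\zeta^k\|_4\ls|\si|\big(k^{1/2}\wedge mk^{-1/2}\big)\qquad(k>q).\label{zL}
\end{gather}
Moreover, for $k>P$ we have $\Delta_k\zeta=aK_k+R_k+R_k'$ with
\begin{equation}\label{zexp}
\|R_k\|_4\ls|\si|m^2k^{-3/2},\qquad\|R'_k\|\ls k^{-1+}(A+\|\p a\|).
\end{equation}
\end{lemm}

\begin{proof}
The bound \eqref{zsup} is immediate from \eqref{N4} and \eqref{zetak}.

\emph{Step 1: proof of \eqref{Abd}.}
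Let $x(s)=\|\p_ta(s)\|$. Then $\|a(t)-a(s)\|\ls E^{1/2}\wedge\int_s^tx$. On $\{x\le E^{3/2}\}$ we have $x^2=\nu\,\Theta(x)$, and we use the Cauchy--Schwarz inequality. On the complement we have $E^{1/2}x=\Theta(x)$. Hence
$$\|a(t)-a(s)\|^2\ls\Big(1+\int_s^t\mu_k\Big)\int_s^t\Theta(x(r))\,dr .$$
With $M=\int_r^t\mu_k\ge k^2(t-r)$, we have $\int_{s<r}\pi_k^t(ds)(1+\int_s^t\mu_k)=(2+M)e^{-M}$. Therefore
$$\int\pi_k^t(ds)\|a(t)-a(s)\|^2\ls\int_{t_0}^te^{-k^2(t-r)/2}\Theta(x(r))\,dr .$$
It follows that $[d_k]\ls\ell_k[\p a]+k^{-1}(q\cI)^{1/2}$. Since $\sum_kk^{1/2}\ell_k\ls\de$ and $\nu^2\le\Theta(x)$, we obtain \eqref{Abd}.

\emph{Step 2: bounds on averages.}
We claim that
\begin{gather}
\|\av\Psi_k^{(l)}\|_4\ls\ell_k^{-l}|\Psi|_k,\qquad\big\|\av{(a(t,x)-b)\Psi}_k\big\|\ls d_k|\Psi|_k,\label{av1}\\
\|\av\Psi_k^*-\av\Psi_k\|+\ell_k\|\av\Psi_k^{(1)}\|+\ell_k^2\|\av\Psi_k^{(2)}\|\ls|\Psi|_k\wedge d_k|\p_b\Psi|_k .\label{av2}
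\end{gather}
We apply Minkowski's inequality in $s$ and Jensen's inequality in $y$, and then integrate in $x$ first. In that integral the parameter $b=a(s,y)$ is constant. As $\ell_k\ge k^{-3/4}$, for $r\in\{2,4\}$ and any $M$ we have
\begin{equation}\label{weight}
\int_\R|\p^l\rho_k(x-y)|\Big(1+\frac{|x-y|}{\ell_k}\Big)^M|\Psi(t,x;b)|^rdx\ls_M\ell_k^{-l}|\Psi|_k^r .
\end{equation}
The same holds for $\Psi(b)-\Psi(b')$, with $|b-b'||\p_b\Psi|_k$ in place of $|\Psi|_k$. This gives the bounds that do not involve $d_k$.

For the others, put
$$e(s,y)=|a(t,y)-a(s,y)|+\ell_k\Big(\int_\R(1+|z|)^{-2}|\p a(t,y+\ell_kz)|^2dz\Big)^{1/2}.$$
Then $\int\pi_k^t(ds)\|e(s)\|^2\ls d_k^2$, and
$$|a(t,x)-a(s,y)|\le(1+|x-y|/\ell_k)^{3/2}e(s,y).$$
With \eqref{weight}, this proves the second bound in \eqref{av1} and the bound on $\av\Psi^*_k-\av\Psi_k$.

For $l=1,2$ we have $\int\p^l\rho_k=0$. We may therefore replace $\Psi(t,x;a(s,y))$ in $\av\Psi_k^{(l)}$ by
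$$\int\rho_k(x-y')\big\{\Psi(t,x;a(s,y))-\Psi(t,x;a(t,y'))\big\}dy'.$$
Apply Jensen's inequality in $(y,y')$. The $x$-integral of the squared bracket against $|\p^l\rho_k(x-y)|\rho_k(x-y')$ is
$$\ls\ell_k^{-l-1}(1+|y-y'|/\ell_k)^{-2}e(s,y)^2|\p_b\Psi|_k^2 .$$
Integration in $y'$ and $y$ completes the proof of \eqref{av2}.

\emph{Step 3: proof of \eqref{Ebd}.}
Differentiating the averages, we find
\begin{align*}
\cE=-q^2\av{\Phi_q}_q+\sum_{k\ge q}\Big\{&\av{(b-a(t,x))\p\Phi_k}_k+\mu_k\big(\av{\Phi_k}^*_k-\av{\Phi_k}_k\big)\\
&-\av{\p\Phi_k}_k^{(1)}-\tfrac12\av{\Phi_k}_k^{(2)}-a\av{\Phi_k}_k^{(1)}\Big\}.
\end{align*}
We use \eqref{N4}, Step 2 and $k\ell_k\ge1$. Up to the factor $|\si|$, the first term is $O(q^{3/2})$, and the next four are $O(k^{1/2}d_k+\nu k^{-1/2})$. For the last term we take the geometric mean of the two bounds in \eqref{av2}, and use $d_k\le k^{-1/2}A$:
$$\sum_k\|a\|_\infty\ell_k^{-1}k^{-1/2}(d_k/k)^{1/2}\ls\de^{-1}q^{-3/4}\|a\|_\infty A^{1/2}.$$
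Since $a$ has mean zero,
\begin{equation}\label{agmon}
\|a\|_\infty\ls\|a\|^{1/2}\|\p a\|^{1/2}\ls\de^{3/2}q^{3/4}\|\p a\|^{1/2}.
\end{equation}
So the last sum is $O(A+\de\|\p a\|)$.

\emph{Step 4: the remaining bounds.}
By Bernstein's inequality and $n\le k$,
$$\int\pi_k^t(ds)\|a(s)\|_\infty^2\ls\|a(t)\|_\infty^2+nd_k^2\ls m^2 .$$
The fields averaged in \eqref{zetak} for $k>q$ vanish at $b=0$. So \eqref{zL} follows from \eqref{weight} and \eqref{N4} with $i=0,1$.

For $j>q$, \eqref{taylor} gives
$$\zeta^j=aK_j+(\av b_j-a)K_j+\av{\Phi_j}_j^{(1)}+\av{\p\Phi_j-X_j-bK_j}_j .$$
By \eqref{N4} with $i=2$, the last term is $O(|\si|m^2j^{-3/2})$ in $L^4$. By Step 2, the two middle terms are $O(j^{-1/2+}d_j)$ in $L^2$. Apply $\Delta_k$, sum over $j\sim k$, and use \eqref{comm} for $\Delta_k(aK)-aK_k$. This proves \eqref{zexp}.
\end{proof}

\section{Energy estimate}\label{s4}

\subsection{The energy and its frequency}

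Put
$$U^\flat=M_PY+M_{\sqrt q}W,\qquad z=\zeta-U^\flat,\qquad v=w-z,\qquad B=\cL\p^{-1}U^\flat .$$
The field $U^\flat$ has spectrum in $[-P/8,P/8]$. By \eqref{N1} and \eqref{moll}, $\|U^\flat\|_\infty\ls q^{0+}$ and $\|B\|_\infty\ls P^{1+}$. The function $v$ has mean zero and is $C^1$ in time. It solves
\begin{equation}\label{veq}
\cL v=\p(\tfrac12vv+F),\qquad F=G-\tfrac12vv-a\,\p\phi-\cE+B .
\end{equation}
Using $\frac12ww-\frac12vv=w\zeta-wU^\flat-\frac12zz$, we can rewrite the flux as
\begin{equation}\label{flux}
F=w_{>n}X+v_{>n}\zeta+z_{>n}\zeta-\tfrac12zz+w(U-U^\flat)+G_0+B-\cE .
\end{equation}

Our energy is
\begin{equation}\label{V}
V(t)=\max_{N\ge N_0}\big\{\|v(t)\|_{(N)}^2-N^{2/3}\big\}.
\end{equation}
Let $N=N(t)$ be the largest maximizer, and put
\begin{gather*}
f=(1-N^{-2}\p^2)^{-1}v,\qquad r=v-f=-N^{-2}\p^2f,\\
D=\|\p f\|^2+N^2\|r\|^2,\qquad\cD=D+N^{8/3},\qquad\cB^2=q^2+\int_J\cD\,dt .
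\end{gather*}
Thus $D$ is the dissipation. Note that $q^3=\de^2N_0^{8/3}\le\de^2\cD$. We call a function $g$ \emph{negligible} if $\int_J\|g\|_{(N(t))}^2dt\ls q^{-c}\cB^2$.

Until the proof of Proposition \ref{apriori} we assume
\begin{equation}\label{boot}
\|w(t_0)\|^2\le E/16,\qquad V\le E\quad\text{and}\quad\|a\|_\infty\le q^2\quad\text{on }J .
\end{equation}
By \eqref{zsup},
\begin{equation}\label{z1}
\|z_{\le q}\|_\infty\ls q^{1/2+},\qquad\|z\|_\infty\ls q^{1+}.
\end{equation}
Also $\|v_{\le n}\|^2\ls\|v\|_{(N_0)}^2\le2E$. Hence $\|a\|^2\ls E$, and all of Lemma \ref{corr} applies. It gives
\begin{equation}\label{z2}
\|z\|\ls q^{3/4},\qquad\|z_k\|\ls q^{3/2}k^{-1/2},\qquad\|z\|_4^2+\|\zeta\|_4^2\ls|\si|^2m+q^{1+}.
\end{equation}

\begin{lemm}\label{maxi}
On $J$ we have $\cD\le4D+N_0^{8/3}$, $\|v\|^2\ls D$, $\|\p a\|\ls\cD^{1/2}$, and
\begin{gather}
\|v_k\|\ls N^{4/3}k^{-1}\quad(k\le N),\qquad\|v_k\|\ls k^{1/3}\quad(k\ge N),\label{m1}\\
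\|v_k\|+\|v_{>k}\|\ls\cD^{1/2}/(k\wedge N),\qquad\|w_{\le k}\|\ls q^{3/2}+k^{1/3},\label{m2}\\
\|w\|+q^{3/2}\ls(N_0/N)\cD^{1/2},\label{m3}\\
N^{1/2+}\big(\|v_{>n}\|+\|z\|\big)\ls q^{-c}\cD^{1/2}.\label{m4}
\end{gather}
\end{lemm}

\begin{proof}
The derivative of $\|v\|_{(N)}^2$ in $N$ is $2N^{-3}\|\p f\|^2$. So $\|\p f\|^2\le\frac13N^{8/3}$, with equality unless $N=N_0$. This gives the bound on $\cD$ and the first half of \eqref{m1}. For $k\ge N$, maximality gives
$$\|v_k\|^2\ls\|v\|_{(2k)}^2-\|v\|_{(N)}^2\le(2k)^{2/3}.$$
The decomposition $v=f+r$ gives $\|v\|^2\ls D$ and the first half of \eqref{m2}. With \eqref{z1} it also gives $\|\p a\|\ls\cD^{1/2}+nq^{1/2+}\ls\cD^{1/2}$.

Since $V\le E$, we have $\|v\|_{(N')}^2\le E+N'^{2/3}$ for all $N'\ge N_0$. This yields the second half of \eqref{m2}, and $\|f\|^2\le E+N^{2/3}$. Therefore
$$\|v\|+q^{3/2}\ls q^{3/2}+N^{-1}\cD^{1/2}\ls\big((N_0/N)^{4/3}+N^{-1}\big)\cD^{1/2},$$
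which implies \eqref{m3}. Combining this with \eqref{m2}, we get
$$\|v_{>n}\|\ls\big(n^{-3/5}(N_0/N)^{8/15}+N^{-1}\big)\cD^{1/2}.$$
Now $\frac8{15}>\frac12$ and $\frac35\cdot\frac{19}{20}>\frac12\cdot\frac98$. Together with $\|z\|\ls N^{2/3}$, this proves \eqref{m4}.
\end{proof}

We record three product bounds. First, if $\|g_{\le k}\|_\infty\ls(k\vee q)^{1/2+}$ for all $k$, which is the case for $g=X$ and $g=\zeta$, then
\begin{equation}\label{para}
\|y\prec g\|_{(N)}+\|g\prec y\|_{(N)}\ls N^{1/2+}\|y\| .
\end{equation}
Second, let $k\ge q$ and let $y$ have spectrum in $[-k,k]$. Splitting off the paraproduct $y\prec\Pi_k$ and using \eqref{N3}, we get, for every $N'\ge1$,
\begin{equation}\label{Pi}
\|y\cdot\Pi_k\|_{(N')}\ls k^{0+}\Big((N'/k)^{1/3}\|y\|+\sum_{j\ls k}(j/k)^{1/2}\|y_j\|\Big).
\end{equation}
Third, by \eqref{m3},
\begin{equation}\label{gain}
q^{0+}(N/P)^{1/3}\big(\|w\|+q^{3/2}\big)\ls q^{-1/24+}\cD^{1/2}.
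\end{equation}

\subsection{The resonant product at high frequencies}

The next lemma uses the paracontrolled ansatz of \cite{GIP,GP17}, block by block and in $L^2(J\times\T)$.

\begin{lemm}\label{reso}
We have $[w_k]\ls k^{-2/5}\cB$ for all $k$, and $\sum_{k>Q}w_k\tilde X_k$ is negligible.
\end{lemm}

\begin{proof}
For $k>Q$ put
$$y^k=w_{\le k/16}+M_kW,\qquad w^\sharp_k=w_k-y^kK_k .$$
Then $\sum_{k>Q}w_k\tilde X_k=\varpi+\varpi'$, where
$$\varpi=\sum_{k>Q}w^\sharp_k\tilde X_k,\qquad\varpi'=\sum_{k>Q}y^k\cdot\Pi_k .$$
Let $\Lambda=\cB+[\varpi]+\sup_kk^{2/5}[w_k]$, which is finite by smoothness. By \eqref{m3}, $[w]+q^{3/2}|J|^{1/2}\ls\cB$. By \eqref{m2} and \eqref{z2},
\begin{equation}\label{low}
[w_k]\ls k^{-1/2}\cB\qquad\text{for }k\le Q .
\end{equation}
In the rest of the proof $k>Q$. Note that $[\p w_{\le Ck}]\ls k^{3/5}\Lambda$.

\emph{Step 1: the term $\varpi'$.}
By \eqref{Pi} there is a function $\varrho(t)$ such that, for all $N'\ge1$,
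\begin{equation}\label{pi2}
\|\varpi'\|_{(N')}\ls Q^{0+}(N'/Q)^{1/3}\big(\|w\|+q^{3/2}\big)+\varrho,\qquad[\varrho]\ls Q^{-2/5+}\Lambda .
\end{equation}
Taking $N'=k$ gives $[\varpi'_{\le Ck}]\ls k^{1/3}\Lambda$. Also $[\sum_{j\le Q}w_j\tilde X_j]\ls Q^{1/10+}\Lambda$. Hence
\begin{equation}\label{res2}
[(w\odot X)_{\le Ck}]\ls k^{1/3}\Lambda .
\end{equation}

\emph{Step 2: the quadratic term.}
We claim that, for $j\gtrsim Q$,
\begin{equation}\label{quad}
\begin{aligned}
\|w_{\le8j}\|_\infty\|w_j\|&\ls j^{5/6}\|w_j\|+j^{1/3}\cD^{1/2},\\
\|\tilde w_j\|\|w_j\|&\ls j^{1/3}\|w_j\|+j^{-1/4}\cD^{1/2}.
\end{aligned}
\end{equation}
Let $j\ge N$. By \eqref{m1}, \eqref{z1} and \eqref{z2}, we have $\|\tilde w_j\|\ls j^{1/3}$ and $\|w_{\le8j}\|_\infty\ls N^{4/3}+j^{5/6}$. Moreover
$$N^{4/3}\|w_j\|\ls N^{1/3}\cD^{1/2}+N^{4/3}q^{3/2}j^{-1/2}\ls j^{1/3}\cD^{1/2}.$$
If $j<N$, then \eqref{m2} and \eqref{z2} give $\|w_j\|\ls\cD^{1/2}/j$ and $\|w_{\le8j}\|\ls j^{3/4}$, so $\|w_{\le8j}\|_\infty\ls j^{5/4}$. In both cases \eqref{quad} follows.

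In $(ww)_k$, we apply the first line of \eqref{quad} to the terms with $j\sim k$. To the resonant terms with $j\gg k$ we apply the second line and Bernstein's inequality from $L^1$ to $L^2$. Since $\frac56-\frac25=\frac{13}{30}$, we get
\begin{equation}\label{ww}
[(ww)_k]\ls k^{13/30}\Lambda .
\end{equation}
In $\p(ww)_{\le k}$ the terms with $j\gg k$ are treated in the same way. The others are bounded by $\|w_{\le Ck}\|_\infty\|\p w_{\le Ck}\|$, with $\|w_{\le Ck}\|_\infty\ls k^{5/4}$. Hence $[\p(ww)_{\le k}]\ls k^{37/20}\Lambda$.

\emph{Step 3: the equation for $w_k^\sharp$.}
By \eqref{weq} and $\cL K=\p X$,
\begin{equation}\label{sharp}
\cL w^\sharp_k=\p(G_k-y^kX_k)+\p y^k(X_k+\p K_k)-(\cL y^k)K_k .
\end{equation}
We expand
\begin{align*}
G_k-y^kX_k={}&\big\{\Delta_k(w\prec X)-w_{\le k/16}X_k\big\}+\Delta_k(X\prec w+wU)\\
&+\big\{\Delta_kG_0-(M_kW)X_k\big\}+\Delta_k\big(w\odot X+\tfrac12ww\big).
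\end{align*}
By \eqref{comm} and \eqref{N1}, the first line has $[\,\cdot\,]$-norm $O(k^{1/10+}\Lambda)$. The bracket in the second line is $O(k^{0+})$ in $L^\infty$, by \eqref{comm}, \eqref{N1} and \eqref{moll}. With \eqref{res2} and \eqref{ww} we obtain $[G_k-y^kX_k]\ls k^{13/30}\Lambda$.

The second term of \eqref{sharp} has norm $O(k^{11/10+}\Lambda)$. For the third, \eqref{N1} and \eqref{res2} give $[(G-\frac12ww)_{\le k}]\ls k^{1/2+}\Lambda$. With Step 2 and \eqref{moll}, this gives $[\cL y^k]\ls k^{37/20}\Lambda$. So the third term has norm $O(k^{27/20+}\Lambda)$. Altogether, $[\cL w_k^\sharp]\ls k^{43/30}\Lambda$.

The spectrum of $w_k^\sharp$ lies in an annulus of size $k$, and $\|w_k^\sharp(t_0)\|\ls q^{3/2}$. Duhamel's formula and Young's inequality give
$$[w_k^\sharp]\ls k^{-2}[\cL w_k^\sharp]+k^{-1}q^{3/2}\ls k^{-17/30}\Lambda,$$
where we used $\cB\ge q$. Consequently $[\varpi]\ls Q^{-1/15+}\Lambda$ and $[w_k]\ls k^{-1/2+}\Lambda$.

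With \eqref{low} we get $\Lambda\ls\cB+Q^{-1/15+}\Lambda$. Hence $\Lambda\ls\cB$ for large $q$, and $\varpi$ is negligible. So is $\varpi'$, by \eqref{pi2} with $N'=N(t)$ and \eqref{gain}.
\end{proof}

\subsection{Estimate of the flux}

Let $\cF=\int_J\|F\|_{(N)}^2dt+[\cE]^2$.

\begin{lemm}\label{F1}
$\cF\ls(|\si|^2+q^{-c})(\de^2\cB^2+\cI)+q^{-c}\cB^2$.
\end{lemm}

\begin{proof}
By \eqref{Abd}, \eqref{Ebd}, \eqref{agmon} and Lemma \ref{maxi},
\begin{equation}\label{mE}
[m]^2\ls\de^2\cB^2+\cI,\qquad[\cE]^2\ls|\si|^2(\de^2\cB^2+\cI).
\end{equation}
It suffices to show that each of the other terms in \eqref{flux} is negligible, up to a term whose $L^2(\T)$-norm is $O((|\si|+q^{-c})m)$.

The terms $G_0$ and $B$ are negligible, since $\|G_0\|_{(N)}\ls N^{1/2+}$ and $\|B\|\ls q^{5/4+}$. The terms $z_{>n}\zeta$ and $zz$ are covered by \eqref{z2}.

\emph{The term $w(U-U^\flat)$.}
By \eqref{moll}, $\|W-M_{\sqrt q}W\|_\infty\ls q^{-1/4+}$, so this part is negligible. For $Y'=Y-M_PY$, \eqref{N1} and \eqref{moll} give
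$$\|Y'_k\|_\infty\ls(k\vee P)^{0+}(1\wedge k/P).$$
Hence $\|w\prec Y'\|_{(N)}\ls q^{0+}(N/P)^{1/3}\|w\|$, which is negligible by \eqref{gain}. The rest of the product is $\sum_kw_kY'_{\le8k}$. By Lemma \ref{reso} its $[\,\cdot\,]$-norm is $O(P^{-2/5+}\cB)$.

\emph{The term $v_{>n}\zeta$.}
The two paraproducts are negligible by \eqref{para} and \eqref{m4}. By \eqref{zsup} and \eqref{m2},
$$\|v_{>n}\odot\zeta\|\ls\cD^{1/2}\sum_{k\ge n}\frac{k^{0+}\big((k\vee q)^{1/2}\wedge q^2k^{-1/2}\big)}{k\wedge N}\ls\Big(\frac{q^{1/2+}}n+\frac{q^{1+}}{N_0}\Big)\cD^{1/2}.$$

\emph{The term $w_{>n}X$.}
The two paraproducts, and the resonant terms with $k<4n$, are $O(N^{1/2+}\|w_{>n}\|)$ in $\|\cdot\|_{(N)}$. They are negligible by \eqref{m4}. The resonant terms with $k>Q$ are negligible by Lemma \ref{reso}. What remains is $\sum_{4n\le k\le Q}(v_k+z_k)\tilde X_k$.

By \eqref{m2}, the part containing $v$ has norm $\ls q^{0+}(n^{-1/2}+Q^{1/2}/N_0)\cD^{1/2}$, so it is negligible. For the part containing $z$, \eqref{N1}, \eqref{N4} and \eqref{zL} give
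$$\|z_k\|_4+\|\tilde X_k\|_4\ls|\si|k^{1/2}+q^{1/2+}.$$
So the terms with $k\le m$ contribute $O(|\si|^2m+q^{1+})$. For $k>m$ we have $k>P$, hence $z_k=\Delta_k\zeta$, and we use \eqref{zexp}:
$$\sum_{k>m}\|R_k\tilde X_k\|\ls|\si|m,\qquad\sum_{k>m}\|R_k'\tilde X_k\|\ls P^{-1/2+}(m+\cD^{1/2}).$$
Finally, $a$ has spectrum in $[-2n,2n]$ and $n\le N$. So \eqref{Pi} gives
$$\sum_{k>m}\|a\cdot\Pi_k\|_{(N)}\ls q^{0+}(N/P)^{1/3}\|a\|,$$
which is negligible by \eqref{gain}.
\end{proof}

\begin{lemm}\label{F2}
$\cI\ls\de^2\cB^2+q^{-2/3}\cF$.
\end{lemm}

\begin{proof}
By \eqref{weq} and \eqref{veq},
$$\p_ta=\tfrac12\p^2a+\p(F+\cE-B)_{\le n}+\p(a\,\p\phi)_{\le n}+\tfrac12\p(vv)_{\le n}.$$
Since $\Theta$ is increasing and $\Theta(x+y)\ls\Theta(x)+\Theta(y)$, we may treat the terms separately.

The first two have norm $O(ny)$, where $y=\cD^{1/2}+\|F\|_{(N)}+\|\cE\|\ge q^{3/2}$. Here
$$q^{-1}\Theta(ny)\le n^{4/3}q^{-2}y^2\le q^{-2/3}y^2 .$$
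The third involves only $(\p\phi)_{\le4n}$, so its norm is $O(nq^{3/2}q^{1/2+})$. It contributes $q^{44/15+}\le\de^2\cD$.

For the last term, let first $N\le Q$. Then $\|f\|^2\ls E$, so $\|f\|_\infty\ls(E\cD)^{1/4}$. Therefore
$$\|\p(ff+2fr)_{\le n}\|\ls\|f\|_\infty(\|\p f\|+n\|r\|)\ls E^{1/4}\cD^{3/4}.$$
By $\Theta(x)\le x^{4/3}$, this contributes $q^{-1}E^{1/3}\cD=\de^2\cD$. Next, $\|\p(rr)_{\le n}\|\ls n^{3/2}N^{-2}\cD$. By $\Theta(x)\le E^{1/2}x$, this contributes at most $q^{-13/40}\cD$.

If $N>Q$, we use $\|\p(vv)_{\le n}\|\ls n^{3/2}\|v\|^2\ls n^{3/2}(E+N^{-2}\cD)$. The only new contribution is $q^{-1}n^{3/2}E^{3/2}\le q^5\le q^{-1/3}\cD$.
\end{proof}

The quantities $\cF$ and $\cI$ are finite. So for large $q$ the two lemmas give
\begin{equation}\label{Ffinal}
\cF\ls(|\si|^2\de^2+q^{-c})\cB^2 .
\end{equation}

\subsection{A priori bound}

\begin{prop}\label{apriori}
There are $c_0,C_0>0$, depending on $\si$ only through $\si_0$, with the following property. Let $|\si|^2T_0\le c_0$ and $t_0>0$. Let $J'$ be the part of $[t_0,t_0+T_0]$ on which $h^\e$ exists. Then
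$$\sup_{J'}\|w\|_{\cC^{-5/6}}^2+\int_{J'}\|w\|^2dt\le C_0\big(\|w(t_0)\|^2+\Xi^3+C(T_0)\big).$$
Here $\Xi$ is associated with any interval containing $[t_0,t_0+T_0]$.
\end{prop}

\begin{proof}
Assume \eqref{boot} on $J=[t_0,t_1]\subset J'$. The function $V$ is Lipschitz on $J$. At almost every time, its derivative equals that of $\|v\|_{(N)}^2$ with $N$ frozen at the maximizer. By \eqref{veq},
$$\tfrac d{dt}V=-D-\av{\p f,vv}_{L^2}-2\av{\p f,F}_{L^2}.$$
The last term is at most $2D^{1/2}\|F\|_{(N)}$ in absolute value.

By \eqref{sym} and integration by parts, $\av{\p f,ff}_{L^2}=0$ and $2\av{\p f,fr}_{L^2}=N^{-2}\av{\p f,\p f\,\p f}_{L^2}$. Hence
$$|\av{\p f,vv}_{L^2}|\ls\|\p f\|_\infty\big(N^{-2}\|\p f\|^2+\|r\|^2\big)=N^{-2}\|\p f\|_\infty D .$$
By \eqref{m1},
$$\|\p f\|_\infty\ls\sum_{k\le N}k^{1/2}N^{4/3}+\sum_{k>N}k^{1/2}\,\frac{N^2}k\,k^{1/3}\ls N^{11/6}.$$
So the cubic term is $O(N_0^{-1/6}D)$, and $V(t_1)+\frac12\int_JD\le V(t_0)+C\cF$.

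Now use \eqref{Ffinal} and $\cB^2\le4\int_JD+\de^{-2}q^3T_0+q^2$. Fix $\de$ so small that the multiple of $\int_JD$ can be absorbed. This choice depends on $\si$ only through $\si_0$. Also $V(t_0)\le\|v(t_0)\|^2\le E/4$, by \eqref{z2}. Thus
$$V(t_1)+\tfrac14\int_JD\,dt\le\tfrac14E+C|\si|^2q^3T_0+o(q^3)\le\tfrac34E,$$
provided that $|\si|^2T_0\le c_0:=\de^6/(4C)$ and $q$ is large in terms of $T_0$. Moreover $\|a\|_\infty\ls(nE)^{1/2}=o(q^2)$.

Take the smallest admissible $q\ge\Xi$ that is this large and satisfies $E\ge16\|w(t_0)\|^2$. Then $\|a(t_0)\|_\infty<q^2$, and Lemma \ref{corr} at time $t_0$ gives $V(t_0)\le E/4$. We have just seen that the bounds on $V$ and $a$ in \eqref{boot} improve strictly wherever they hold. By continuity, they hold on all of $J'$.

Now \eqref{m2} gives $\|w_k\|_\infty\ls q^{3/2}k^{5/6}$. Since $V\ge-N_0^{2/3}\ge-E$, we also have $\int_{J'}D\le8E$. Hence $\int_{J'}\|w\|^2\ls\int_{J'}D+T_0q^{3/2}\ls E$. Finally $q^3\ls_\de\|w(t_0)\|^2+\Xi^3+C(T_0)$.
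\end{proof}

\section{Global existence}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $T$, and take $T_0\le1$ with $|\si|^2T_0\le c_0$. Let $\Xi^\e=\Xi([0,T+2])$ and $R=\Xi^\e+\|h(0)\|_{\cC^\theta}$. By Proposition \ref{local}, the solution exists up to a time $t_0=R^{-C}$, and $\|w(t_0)\|\le R^{C}$.

Suppose that the solution is alive at a time $t_i\le T$. By Proposition \ref{apriori}, $\|\p h^\e\|_{\cC^{-5/6}}$ stays bounded on $[t_i,t_i+T_0]$ as long as the solution exists. By Proposition \ref{local} with exponent $\frac16$, it therefore exists on this whole interval. The integral bound provides $t_{i+1}\in[t_i+T_0/2,t_i+T_0]$ with
\begin{equation}\label{rec}
\|w(t_{i+1})\|^2\le2C_0T_0^{-1}\big(\|w(t_i)\|^2+\Xi^3+C(T_0)\big).
\end{equation}
After at most $2T/T_0+1$ steps we obtain $\sup_{[t_0,T]}\|\p h^\e\|_{\cC^{-5/6}}\le R^C$.

Apply Proposition \ref{local}(2) on overlapping intervals of length $R^{-C}$. This improves the regularity to $\cC^{\theta-1}$ and bounds the increments of the spatial mean. So \eqref{main} holds for $h^\e$.

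Choose $\e_i\downarrow0$ along which the drivers converge almost surely, and let $\Xi_T=\liminf_i\Xi^{\e_i}$. By Fatou's lemma, $\Xi_T$ has all moments. By continuity of the solution map, \eqref{main} holds on $[0,T]\cap[0,\Ts)$ for every $h(0)$. The blow-up criterion then gives $\Ts\ge T$, and $T$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\si_0=1$, $T_0=4C_0$ and $\si_*^2=1\wedge(c_0/T_0)$. Then \eqref{rec} is a contraction with ratio $\frac12$.

For $i\ge0$ let $\Xi_i=\Xi([iT_0,(i+2)T_0])$, and let $\Xi_i=0$ for $i<0$. At each step we use one of these intervals that contains $[t_i,t_i+T_0]$. Iterating \eqref{rec} and applying Proposition \ref{apriori} once more, we get for $t\ge t_0$
$$\|w(t)\|_{\cC^{-5/6}}^2\ls1+\|w(t_0)\|^2+\sum_{l\ge0}2^{-l}\max_{|i-t/T_0|\le l+2}\Xi_i^3 .$$
The moments of the right-hand side are bounded uniformly in $t$ and $\e$. Proposition \ref{local}(2) and Fatou's lemma give the asserted bound. They also give $\sup_{t\ge1}\mathbb E\|\p h(t)\|_{\cC^{\theta'-1}}<\infty$ for some $\theta'>\theta$.

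The process $\p h$ is Markov; the argument in \cite[Section 5.4]{FH} uses only uniqueness and non-explosion. It is Feller by continuity of the solution map. Since $\cC^{\theta'-1}$ embeds compactly in $\cC^{\theta-1}$, the Krylov--Bogoliubov argument gives an invariant measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We begin with a classical fact about $2\times2$ systems; compare \cite{St}. On real traceless $2\times2$ matrices, the quadratic form $-\det$ has signature $(2,1)$. By assumption it is non-negative on the space $\mathcal V$ of traceless parts of the matrices $\Ga(a)$.

Suppose that it is positive definite on $\mathcal V$. Then $\mathcal V$ is orthogonal to a traceless matrix of determinant one. In a suitable basis this matrix is a rotation by a right angle, and its orthogonal complement consists of symmetric matrices. So $\Ga$ is symmetrizable and Theorem \ref{thm1} applies.

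Otherwise $\mathcal V$ contains a non-zero nilpotent matrix, and by semi-definiteness $\mathcal V$ is orthogonal to it. In a suitable basis all $\Ga(a)$ are then upper triangular. So $h^2$ solves a closed scalar equation, to which Theorem \ref{thm1} applies. At the level of \eqref{kpze}, and with ordinary products,
$$\cL h^1=\tfrac\lambda2(\p h^1)^2+\beta\,\p h^1\p h^2+(\text{terms not involving }h^1)$$
for some constants $\lambda,\beta$. Fix $T$ and $h(0)$. Almost surely there is a sequence of $\e$ along which the drivers converge and $h^2$ is bounded in $C([0,T+1],\cC^\theta)$.

Let $t_0\in(0,T]$, and let $\psi(x)=(e^{\lambda x}-1)/\lambda$, with $\psi(x)=x$ if $\lambda=0$. Choose $\vartheta\in(0,1)$, depending only on a bound for $\|h^1(t_0)\|_{\cC^\theta}$, such that $\hat h=\psi^{-1}(\vartheta\psi(h^1(t_0)))$ has $\cC^\theta$-norm at most one. Let $g_0$ and $g_1$ be the first components of the solutions started at time $t_0$ from $(0,h^2(t_0))$ and $(\hat h,h^2(t_0))$. By Proposition \ref{local}, they exist and are bounded in $\cC^\theta$ for a time $\tau$ that does not depend on $t_0$, $h^1$ or $\e$.

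Both $\psi(h^1-g_0)$ and $\psi(g_1-g_0)$ solve the linear equation $\cL y=(\lambda\p g_0+\beta\p h^2)\p y$. Hence
$$\psi(h^1-g_0)=\vartheta^{-1}\psi(g_1-g_0),$$
and the maximum principle gives $|h^1-g_0|\le\|h^1(t_0)\|_\infty$. These two facts bound $\|h^1\|_{\cC^\theta}$ on $[t_0,t_0+\tau]$, uniformly in $\e$. We iterate up to time $T$ and pass to the limit as before.
\end{proof}

\section{Blow-up}\label{s6}

As for the deterministic complex Burgers equation \cite{PS}, the singularities come from zeros of the Cole-Hopf transform. We detect them by a winding number.

\begin{proof}[Proof of Theorem \ref{thm4}]
The map $\omega$ is onto $\mathbb C$. Indeed, if $\omega=\lambda\omega_0$ with $\omega_0\ne0$ real-valued, then multiplicativity forces $\lambda\in\R$. Put $g=\omega(h)$ and $Z_0=e^{g(0)}$. Let $Z$ be the It\^o solution of the linear equation
$$\cL Z=Z\,\omega(\si\xi),\qquad Z(0)=Z_0,$$
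and let $Z^\e$ be the solution with $\xi^\e$ in place of $\xi$. Both are global and continuous, and $Z^\e(t,x)\to Z(t,x)$ in $L^2(\mathbb P)$. The standard proofs \cite{BC} apply unchanged to complex coefficients.

By It\^o's formula, $e^{\omega(h^\e)}=e^{c_\e t}Z^\e$ for a constant $c_\e\in\mathbb C$, as long as $h^\e$ exists. Letting $\e\downarrow0$, we find that almost surely on $\{\Ts>\tau\}$,
$$Z(\tau,x)=Z(\tau,0)\,e^{g(\tau,x)-g(\tau,0)}\qquad\text{for all }x\in\T .$$
So it suffices to show the following for all small $\tau$: with positive probability, $Z(\tau,\cdot)$ has no zero and winds once around the origin.

On $[0,1]\times\R$ consider $\gamma(t,x)=1-\chi_0(t)+\chi_0(t)e^{\sqrt{-1}\,\vartheta(x)}$. Here $\chi_0$ and $\vartheta$ are smooth and non-decreasing. The function $\chi_0$ equals $0$ near $t=0$ and $1$ near $t=1$. The function $\vartheta$ equals $0$ for $x\le-1$ and $2\pi$ for $x\ge1$. We require that they cross $\frac12$ and $\pi$, respectively, with positive derivative.

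Then $\gamma$ has a single zero $(t_*,x_*)$. At this point $c_1=\p_t\gamma$ and $c_2=\p\gamma$ are linearly independent over $\R$. Using a cut-off in a small neighbourhood of the zero, replace $\gamma$ by the polynomial
$$c_1\big(t-t_*+(x-x_*)^2\big)+c_2(x-x_*),$$
which solves the heat equation. It agrees with $\gamma$ to first order, so no new zero appears. Now $\Upsilon=\cL\gamma/\gamma$ is smooth and bounded, and it vanishes near the zero and for $|x|\ge1$.

For small $\tau$ and $|x|\le\frac12$, put
$$\gamma_\tau(t,x)=\gamma(t/\tau,x/\sqrt\tau),\qquad\Upsilon_\tau(t,x)=\tau^{-1}\Upsilon(t/\tau,x/\sqrt\tau).$$
Since $\omega\circ\si$ is onto, the Cameron--Martin theorem gives an equivalent probability measure under which
$$\cL Z=\Upsilon_\tau Z+Z\,\omega(\si\xi')\qquad\text{on }[0,\tau],$$
with a white noise $\xi'$. Note that $\int_0^\tau\|\Upsilon_\tau\|_\infty dt\le\|\Upsilon\|_\infty$. By the Burkholder--Davis--Gundy and Gronwall inequalities, the moments of $Z(t,x)$ under the new measure are bounded uniformly in $\tau$. By Kolmogorov's criterion, the stochastic convolution of $Z\,\omega(\si\xi')$ then tends to zero as $\tau\downarrow0$, uniformly on $[0,\tau]\times\T$ and in probability.

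The function $y=(e^{t\p^2/2}Z_0)\gamma_\tau$ satisfies $y(0)=Z_0$ and
$$(\cL-\Upsilon_\tau)y=-(\p e^{t\p^2/2}Z_0)\,\p\gamma_\tau=O\big(t^{(\theta-1)/2}\tau^{-1/2}\big).$$
The right-hand side has time integral $O(\tau^{\theta/2})$. By Gronwall's inequality, $\|Z(\tau)-y(\tau)\|_\infty\to0$ in probability under the new measures.

For small $\tau$, the function $y(\tau,\cdot)$ has modulus at least $\frac12\min|Z_0|$ and winding number one. So $Z(\tau,\cdot)$ has no zero and winding number one with positive probability under the new measure. By equivalence, the same is true under $\mathbb P$.
\end{proof}

\end{document}
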